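# A sharp tail threshold for the Poisson boundary of a CAT(0) cube complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fernós proved that, for a proper nonelementary action on a finite-dimensional CAT(0) cube complex, the Roller boundary is the Poisson boundary of every generating measure with both finite entropy and finite logarithmic moment. We show that either hypothesis alone suffices, and that finite entropy can be weakened to $\sum\mu(g)\log\log(e/\mu(g))<\infty$. We also weaken properness. These results follow from a tail condition, which we prove is optimal. The same condition extends the finite-entropy theorem of Chawla, Forghani, Frisch and Tiozzo for acylindrically hyperbolic groups.

## 1. Introduction

Throughout, $\Gamma$ is a countable group and $\mu$ is a *generating* probability measure, meaning that its support generates $\Gamma$ as a semigroup. The random walk is $w_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. For an isometric action with base point $o$, put

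$$|g|=d(o,go),\qquad I(g)=\log\frac1{\mu(g)}.$$

Finite entropy means $\mathbb E\,I(g_1)<\infty$. Finite logarithmic moment means $\mathbb E\log(1+|g_1|)<\infty$.

### Previous results

- Nevo and Sageev [NS] realized the Poisson boundary on the Roller boundary for proper cocompact actions. Fernós [F] did so for all proper nonelementary actions, assuming finite entropy and finite logarithmic moment. Both use Kaimanovich's strip criterion [K].
- Chawla, Forghani, Frisch and Tiozzo [CFFT1] identified the Poisson boundary under finite entropy alone for actions on hyperbolic spaces with a WPD element. This covers proper essential nonelementary actions on *irreducible* cube complexes, with a different model of the boundary. In [CFFT2] they treat discrete subgroups of semisimple Lie groups, again under finite entropy.
- For free *semigroups*, either finite entropy or finite logarithmic moment suffices. See Forghani and Tiozzo [FT], who credit the second case to Forghani and Kaimanovich.
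- Some hypothesis is needed. Chawla and Frisch [CF] constructed a measure on the free group $F_2$ whose Poisson boundary is strictly larger than the boundary of the tree.

### New results

Our hypothesis on the measure is the following.

> **(T)** For at least one of the two functions $\ell=I$ and $\ell=|\cdot|$,
> $$\mu\{g:\ell(g)>R\}=o\!\left(\frac{\log\log\log R}{\log R}\right)\qquad(R\to\infty).$$

By Markov's inequality, (T) follows from **any one** of these conditions:

1. finite entropy;
2. finite logarithmic moment;
3. $\sum_g\mu(g)\log\log(e/\mu(g))<\infty$.

Let $\Gamma$ act on a finite-dimensional, second countable CAT(0) cube complex $X$, with Roller compactification $\overline X=X\sqcup\partial X$. We identify $X$ with its vertex set and use the combinatorial metric. The action is *nonelementary* if it has no finite orbit in $X$ or in the visual boundary. It is *essential* if an orbit goes arbitrarily deep into every halfspace.

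For an essential nonelementary action, $\overline X$ has a unique minimal nonempty closed invariant subset $\Lambda$ (Lemma 3). We replace properness by the following condition.

> **(W)** There are $\eta,\eta'\in\Lambda$ and finitely many halfspaces, each containing $\eta$ but not $\eta'$, whose stabilizers have finite intersection.

Proper actions, actions with finite vertex stabilizers, and acylindrical actions all satisfy (W), by Lemma 4.

**Theorem A.** *Let $\Gamma$ act essentially and nonelementarily on a finite-dimensional CAT(0) cube complex $X$. Suppose the action is proper, or more generally satisfies (W). If $\mu$ satisfies (T), then there is a probability measure $\lambda$ on $\partial X$, carried by the regular points, such that $(\partial X,\lambda)$ is the Poisson boundary of $(\Gamma,\mu)$.*

As in [F], a general nonelementary action is handled by passing to its essential core. This is an invariant convex subcomplex [CS, Proposition 3.5], after a cubical subdivision if some wall is inverted. Properness and (T) pass to the core.

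**Theorem B.** *There is a generating measure $\mu$ on $F_2$, acting on its Cayley tree, such that for both $\ell=I$ and $\ell=|\cdot|$,*

$$\mu\{g:\ell(g)>R\}=O\!\left(\frac{\log\log\log R}{\log R}\right),$$

*but $\partial F_2$ with the hitting measure is a proper quotient of the Poisson boundary.*

Thus $o$ cannot be replaced by $O$ in (T). The example has $\mathbb E\log^p(1+\ell(g_1))<\infty$ for every $p<1$, so the exponent $1$ in conditions 2 and 3 is also optimal.

**Theorem C.** *Let $\Gamma$ act nonelementarily on a separable geodesic hyperbolic space $Y$, with a loxodromic WPD element. If $\mu$ satisfies (T), then $\partial Y$ with the hitting measure is the Poisson boundary.*

To my knowledge, Theorem A is already new for finite-entropy measures when $X$ is reducible. For example, it applies to the simple lattices of Burger and Mozes [BM] in products of trees. These are neither acylindrically hyperbolic nor linear, so they are not covered by [CFFT1, CFFT2]. The infinite-entropy statements and the sharp threshold appear to be new even for $F_2$.

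### Method

Following the "pin-down" strategy of [CFFT1], we use the boundary point to place $w_n$ in a short list. We construct the list differently.

Consider a finite set $F$ of vertices in a rooted tree. Call an edge *light* if its lower endpoint has at most half as many descendants in $F$ as its upper endpoint. A ray crosses at most $1+\log_2\#F$ light edges before leaving the subtree spanned by $F$ and the root. This is the heavy–light count of Sleator and Tarjan [ST]. A walk at a point of $F$ escapes through an adjacent light edge with probability bounded below. In that case, its limit confines that point to a list of size $O(\log\#F)$.

Section 2 shows that such lists identify the boundary even when entropy is infinite. Section 3 constructs them for cube complexes.

## 2. A criterion without finite entropy

Let $(B,\nu)$ be the Poisson boundary, and let $b\in B$ be the boundary point of the walk. Let $\pi:(B,\nu)\to(Z,\lambda)$ be a *$\mu$-boundary*, that is, an equivariant quotient. Put $\xi=\pi(b)$.

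Since $\mu$ is generating, $\nu$ and $\lambda$ are quasi-invariant. Let $T$ be the shift on the increments, which is ergodic. Then $b=w_n\cdot(b\circ T^n)$. Given $g_1,\dots,g_n$, the points $b$ and $\xi$ therefore have laws $w_n\nu$ and $w_n\lambda$. Hence

$$\mathbb P(g_1=x_1,\dots,g_n=x_n\mid b)=\mu(x_1)\cdots\mu(x_n)\,\frac{d(x_1\cdots x_n\nu)}{d\nu}(b),\tag{1}$$

and similarly

$$p_n(g\mid\xi):=\mathbb P(w_n=g\mid\xi)=\mu^{*n}(g)\frac{dg\lambda}{d\lambda}(\xi).$$

The next lemma is one direction of Kaimanovich's conditional entropy criterion [K]; see also [LP]. We prove it because we need it without the finite-entropy assumption.

**Lemma 1.** *If $\pi$ is not an isomorphism, then there is $\alpha>0$ such that, almost surely, $p_n(w_n\mid\xi)\le e^{-2\alpha n}$ for all large $n$.*

*Proof.* Put

$$r(g,y)=\frac{dg\nu}{d\nu}(y)\Big/\frac{dg\lambda}{d\lambda}(\pi y),\qquad f=\log r(g_1,b).$$

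The chain rule gives $r(gh,y)=r(g,y)\,r(h,g^{-1}y)$. Stationarity gives $\mu^{*n}(g)\,\frac{dg\nu}{d\nu}\le1$. Consequently

$$\sum_{i=0}^{n-1}f\circ T^i=\log r(w_n,b)\le-\log p_n(w_n\mid\xi).\tag{2}$$

Moreover,

$$\mathbb E\,e^{-f}=\sum_g\mu(g)\int\frac{dg\lambda}{d\lambda}(\pi y)\,d\nu(y)=1.$$

We have $f\ge1-e^{-f}$, with equality only where $f=0$. So the negative part of $f$ is integrable, $\mathbb Ef\in[0,\infty]$, and $\mathbb Ef=0$ only if $f=0$ almost surely.

Suppose $f=0$ almost surely. Then $r(g,\cdot)=1$ almost everywhere for $g\in\operatorname{supp}\mu$, and hence for all $g$. By (1), the conditional probability given $b$ of every cylinder event is a function of $\xi$. By approximation, this holds for every event. Thus $b$ is a function of $\xi$, contrary to the hypothesis.

Therefore $\mathbb Ef>0$. Choose $K$ with $\mathbb E\min(f,K)>0$. The ergodic theorem for $\min(f,K)$, together with (2), proves the lemma. ∎

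For a nonempty set $F\subset\Gamma$, define

$$\|F\|=\min\Big\{\log\#F,\ \sup_{g\in F}|g|\Big\}.$$

**Definition.** The $\mu$-boundary $(Z,\lambda)$ has *short lists* if there are constants $c,C,k>0$ with the following property. Whenever $\|F\|<\infty$, there are measurable sets $E_g\subset Z$, for $g\in F$, such that

- $g\lambda(E_g)\ge c$ for every $g\in F$;
- each point of $Z$ lies in $E_g$ for at most $C(1+\|F\|)^k$ elements $g\in F$.

**Proposition 2.** *If $(Z,\lambda)$ has short lists and $\mu$ satisfies (T), then $(Z,\lambda)$ is the Poisson boundary.*

*Proof.* Suppose not, and take $\alpha$ from Lemma 1. Put $\varepsilon=\alpha/(2k)$. With $\ell$ as in (T), let

$$A_n=\{g:\ell(g)\le e^{\varepsilon n}\},\qquad F_n=\{x_1\cdots x_n:x_i\in A_n\}.$$

If $\ell=I$, then $\log\#A_n\le e^{\varepsilon n}$. If $\ell=|\cdot|$, then $\ell$ is subadditive. In both cases $\|F_n\|\le ne^{\varepsilon n}$. So for large $n$, the sets $E_g^n$ associated with $F_n$ cover each point at most $e^{\alpha n}$ times.

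Let $\mathcal E_n$ be the event that $w_n\in F_n$ and $\xi\in E^n_{w_n}$. Conditioning on $\xi$ gives

$$\mathbb P\big(\mathcal E_n\cap\{p_n(w_n\mid\xi)\le e^{-2\alpha n}\}\big)\le e^{-\alpha n}.$$

By Borel–Cantelli and Lemma 1, almost surely only finitely many $\mathcal E_n$ occur.

We next show that $w_n\in F_n$ infinitely often, almost surely. Put $m_j=2^{j^2}$ and $q_j=\mu(\Gamma\setminus A_{m_j})$. Condition (T) gives $m_jq_j=o(\log j)$. The events

$$\{g_i\in A_{m_j}\text{ for all }m_{j-1}<i\le m_j\}$$

are independent, and for large $j$ have probability at least $e^{-2m_jq_j}\ge1/j$. So infinitely many of them occur. The probability that $g_i\notin A_{m_j}$ for some $i\le m_{j-1}$ is at most $m_{j-1}q_j=o(4^{-j}\log j)$, which is summable. This proves the assertion.

For each $m$, the first $n\ge m$ with $w_n\in F_n$ is therefore a finite stopping time. Given the increments up to that time, $\xi$ has law $w_n\lambda$. Hence $\mathbb P(\bigcup_{n\ge m}\mathcal E_n)\ge c$ for every $m$. So infinitely many $\mathcal E_n$ occur with probability at least $c$, a contradiction. ∎

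## 3. Cube complexes: proof of Theorem A

In this section the action is essential and nonelementary.

### 3.1. Background

Let $D=\dim X$, and let $X=X_1\times\dots\times X_k$ be the irreducible decomposition. Then $\overline X=\prod\overline X_i$ and $d=\sum d_i$. The group may permute the factors.

We regard halfspaces as clopen subsets of $\overline X$, and write $h^*$ for the complement of $h$. A halfspace has *type $i$* if it comes from $X_i$. Halfspaces of different types are transverse. A pairwise transverse family has at most $D$ members.

A halfspace $h$ *cuts* a set if both $h$ and $h^*$ meet it. For halfspaces $a'\subsetneq a$ of type $i$, write $a'\Subset a$ if no halfspace of type $i$ cuts both $a'$ and $a^*$. This is strong separation in $X_i$. The relation persists if $a'$ is shrunk or $a$ is enlarged.

A point $\zeta\in\overline X$ is *regular* if, for each $i$, it lies in every term of an infinite chain $s_1\Supset s_2\Supset\cdots$ of type $i$. Such a chain has intersection $\{\zeta_i\}$ in $\overline X_i$, so it is a neighbourhood basis of $\zeta_i$ [F, Proposition 7.4, Corollary 7.5].

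We use the following known facts. None requires properness, finite entropy or a moment condition.

- **(F1)** There is a measure $\lambda$ on $\partial X$, carried by the regular points, such that $(\partial X,\lambda)$ is a $\mu$-boundary [F, Theorems 7.1 and 7.7].
- **(F2)** Every halfspace has positive $\lambda$-measure [F, Corollary 3.7].
- **(F3)** Every $\Gamma$-orbit in $\overline X_1\sqcup\dots\sqcup\overline X_k$ is infinite. Indeed, the factor-preserving subgroup acts essentially and nonelementarily on each factor, and so has no finite orbit in its Roller compactification [CFI, Lemma 2.28, Proposition 2.25].
- **(F4)** If $a'\Subset a$ in $X_i$, there is a unique vertex of $X_i$ in $a'$ closest to $a^*$ [CFI, §2.G; FLM, §5.2].

We say that points of $\overline X$ are *in general position* if any two differ in every coordinate.

**Lemma 3.**

1. *The marginals of $\lambda$ on the spaces $\overline X_i$ have no atoms.*
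2. *If $W\subset\overline X$ is open and $\lambda(W)>0$, then finitely many translates of $W$ cover $\overline X$.*

*In particular, $\Lambda=\operatorname{supp}\lambda$ is the unique minimal nonempty closed invariant subset of $\overline X$.*

*Proof.* (1) The average of the marginals is a stationary probability measure on $\bigsqcup\overline X_i$. If it had atoms, those of maximal mass would form a finite invariant set. This contradicts (F3).

(2) By compactness, it suffices to show that every orbit $\Gamma x$ meets $W$. Choose a regular point $\zeta\in W\cap\operatorname{supp}\lambda$. Choose halfspaces $a_i'\Subset a_i$ of type $i$ containing $\zeta$, with $\bigcap_ia_i\subset W$. The set $W'=\bigcap_i a_i'$ has positive measure. Martingale convergence gives $w_n\lambda(W')\to1_{W'}(\xi)$, so $\sup_\gamma\lambda(\gamma W')=1$.

Neumann's lemma [N] says that, if all orbits of an action are infinite, any finite set can be translated off any other finite set. By (F3), there are therefore $x^0,\dots,x^k\in\Gamma x$ in general position. For each type and each pair of these points, choose a halfspace of that type separating the pair.

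By (F2), we can choose $\gamma$ with $\lambda(\gamma W')$ so close to $1$ that all the chosen halfspaces cut $\gamma W'$. They then cut every $\gamma a_i'$. Those of the same type as $\gamma a_i$ therefore do not cut $\gamma a_i^*$. Hence each of the $k$ sets $\gamma a_i^*$ contains at most one of the $k+1$ points. Some $x^j$ lies in $\bigcap_i\gamma a_i\subset\gamma W$, as required.

Finally, $\operatorname{supp}\lambda$ is closed and invariant, and we have shown that it lies in every orbit closure. ∎

By (F1) and part (1), given finitely many sets of positive measure, we can choose a regular point of $\Lambda$ from each so that the chosen points are in general position.

**Lemma 4.** *Suppose there is $R$ such that two vertices $x,y$ have finite common stabilizer whenever $d_i(x,y)\ge R$ for all $i$. Then (W) holds.*

*Proof.* Choose regular $\eta,\eta'\in\Lambda$ in general position. For each $i$, choose a chain $s_{i,1}\Supset s_{i,2}\Supset\cdots$ of type $i$ whose terms contain $\eta$ and not $\eta'$. For $m\ge2$, let $x_{i,m}\in X_i$ be the vertex of $s_{i,m}$ closest to $s_{i,1}^*$.

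The distance from $x_{i,m}$ to $s_{i,1}^*$ is at least $m$. So for large $m$ we have $d_i(x_{i,2},x_{i,m})\ge R$ for every $i$. An element stabilizing all of $s_{i,1},s_{i,2},s_{i,m}$ preserves each factor. By (F4), it fixes the two vertices $(x_{i,2})_i$ and $(x_{i,m})_i$. There are only finitely many such elements. ∎

### 3.2. Depth of halfspaces

For a vertex $x\notin h$, let $\rho(x,h)$ be the number of halfspaces that contain $h$ and not $x$. If $h\subsetneq h'$ and $x\notin h'$, then $\rho(x,h)>\rho(x,h')$.

**Lemma 5.**

1. *Given $\xi\in\overline X$ and $t\in\mathbb N$, at most $D$ halfspaces $h$ satisfy $\xi\in h$, $o\notin h$ and $\rho(o,h)=t$.*
2. *Let $b'\Subset b$ and $h$ have the same type, with $o\notin b\cup h$. If $h\cap b'\ne\varnothing$ and $\rho(o,h)>\rho(o,b')$, then $h\subset b$.*
3. *If $a\Subset h^*$ have type $i$, then $|\rho(x,h)-d_i(x,o)|$ is bounded over the vertices $x\in a$.*

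*Proof.* (1) Two distinct such halfspaces intersect, their complements intersect, and neither contains the other. So they are transverse.

(2) The depth inequality excludes $b'\subset h$. Thus $h$ cuts $b'$, and so it does not cut $b^*$. Since $o\in b^*\cap h^*$, we get $b^*\subset h^*$.

(3) Fix vertices $y\in a$ and $z\in h$. Clearly $\rho(x,h)\le d_i(x,z)$. At least $d_i(x,z)-d_i(y,z)$ halfspaces of type $i$ contain $y$ and $z$ but not $x$. Each cuts $a$, so it does not cut $h$, and therefore contains $h$. Hence $\rho(x,h)\ge d_i(x,z)-d_i(y,z)$. ∎

### 3.3. Construction of the lists

Theorem A follows from (F1), Lemma 4, Proposition 2 and the next result.

**Proposition 6.** *If (W) holds, then $(\partial X,\lambda)$ has short lists.*

*Proof.* **Step 1: a finite configuration of halfspaces.** Let $P_0$ be the finite family given by (W). The clopen sets $\bigcap_{h\in P_0}h$ and $\bigcap_{h\in P_0}h^*$ meet $\Lambda$, so they have positive measure. Choose regular points $\zeta,\zeta'\in\Lambda$ in general position, lying in the first and second set respectively.

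For each $i$, choose a halfspace $h_i$ of type $i$ containing $\zeta$ and not $\zeta'$. Put

$$P=P_0\cup\{h_1,\dots,h_k\},\qquad U=\bigcap_{h\in P}h.$$

Then $\lambda(U)>0$, and the subgroup $H$ stabilizing every member of $P$ is finite.

Choose regular points $\zeta^0,\dots,\zeta^k\in U\cap\Lambda$ in general position. Choose halfspaces of type $i$ with

$$\zeta^j\in b'_{ij}\Subset b_{ij}\subset h_i\qquad(1\le i\le k,\ 0\le j\le k),$$

such that $b_{i0},\dots,b_{ik}$ are pairwise disjoint for each $i$. Each set

$$V_j=U\cap\bigcap_i b'_{ij}$$

is a neighbourhood of $\zeta^j$, and so has positive measure.

Let $P^+$ consist of $P$ and all the $b'_{ij}$. No member of $P^+$ contains $\zeta'$. By regularity, there are halfspaces $a_i\ni\zeta'$ of type $i$ such that $a_i\Subset h^*$ for every $h\in P^+$ of type $i$. Put $W=\bigcap_i a_i$. By Lemma 3, there is a finite set $S\subset\Gamma$ with $\overline X=\bigcup_{s\in S}sW$.

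For each $g\in\Gamma$, choose $s(g)\in S$ with $g^{-1}o\in s(g)W$, and put

$$\hat g=g\,s(g),\qquad t_i(g)=d_i(\hat g^{-1}o,o).$$

Then $\hat g^{-1}o\in W$. By Lemma 5(3), there is an integer $L$ such that for every $g$ and every $h\in P^+$ of type $i$,

$$o\notin\hat gh,\qquad|\rho(o,\hat gh)-t_i(g)|\le L.\tag{3}$$

None of these choices depends on $F$.

**Step 2: choosing a light direction.** Let $\|F\|<\infty$. Split $F$ into at most $k!\,\#S$ classes, according to $s(g)$ and the permutation of the types induced by $\hat g$. It suffices to construct the sets $E_g$ and bound their multiplicity for one class $F'$.

Suppose first that $F$ is finite. For a halfspace $b$, define

$$m_i(b)=\#\{f\in F':\hat fh_i\subset b\}.$$

For $g\in F'$, the halfspaces $\hat gb_{i0},\dots,\hat gb_{ik}$ are disjoint subsets of $\hat gh_i$. So for each $i$, at most one $j$ satisfies $m_i(\hat gb_{ij})>\frac12m_i(\hat gh_i)$. There are $k$ values of $i$ and $k+1$ values of $j$. We can therefore choose $j(g)$ with

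$$m_i(\hat gb_{i,j(g)})\le\tfrac12m_i(\hat gh_i)\qquad\text{for every }i.\tag{4}$$

If $F$ is infinite, put $j(g)=0$.

In both cases define $E_g=\hat gV_{j(g)}$. By quasi-invariance,

$$g\lambda(E_g)\ge\min_{s\in S,\ 0\le j\le k}\lambda(sV_j)>0.$$

**Step 3: counting.** Fix $\xi$, and let $Q=\{g\in F':\xi\in E_g\}$. We claim that each $t_i$ takes $O(1+\|F\|)$ values on $Q$, with a constant independent of $F$ and $\xi$.

First, $t_i(g)$ is an integer between $0$ and $\sup_{f\in F}|f|+\max_{s\in S}|s|$. This proves the claim when $\|F\|=\sup_{f\in F}|f|$.

Otherwise $F$ is finite. Suppose $f,g\in Q$ and $t_i(f)>t_i(g)+2L$. The halfspaces $\hat fh_i$ and $\hat gb'_{i,j(g)}$ have the same type, and both contain $\xi$. By (3) and Lemma 5(2),

$$\hat fh_i\subset\hat gb_{i,j(g)}.$$

By (4), it follows that

$$1\le m_i(\hat fh_i)\le\tfrac12m_i(\hat gh_i).$$

Since $m_i\le\#F$, any set of values of $t_i$ on $Q$ with gaps greater than $2L$ has at most $1+\log_2\#F$ members. So $t_i$ takes at most $(2L+1)(1+\log_2\#F)$ values on $Q$. This proves the claim.

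Finally, fix the vector $(t_1(g),\dots,t_k(g))$. For $g\in Q$ and $h\in P$, the halfspace $\hat gh$ contains $\xi$. By (3) and Lemma 5(1), it has at most $D(2L+1)$ possible values. The tuple $(\hat gh)_{h\in P}$ determines the coset $\hat gH$, and within the class $F'$ the element $\hat g$ determines $g$. Thus at most $\#H\,(D(2L+1))^{\#P}$ elements of $Q$ have the given vector. Therefore $\#Q=O((1+\|F\|)^k)$. ∎

## 4. Sharpness: proof of Theorem B

As in [CF], we stop simple random walk at a randomized time. Recovering earlier positions from record steps is an idea from [FHTV, EK]. To reach the threshold, we make the length of each long step a random function of its initial letters.

Write $1$ for the identity of $F_2$, and $v|_N$ for the prefix of length $N$ of a finite or infinite reduced word $v$.

### 4.1. The measure

Put

$$n_j=4^j,\qquad N_j=2^{100n_j},\qquad\Delta_j=2^{30n_j}.$$

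Then

$$3n_jN_{j-1}+4n_j\le\Delta_j,\qquad 2N_j-4n_j>2\Delta_j.\tag{5}$$

For $j\ge j_0$, let $p_j=8\cdot4^{-j}\log j$, where $j_0\ge2$ is chosen so that $\sum_{j\ge j_0}jp_j\le\frac12$. Put $p_0=1-\sum_{j\ge j_0}p_j\ge\frac12$. We call $0,j_0,j_0+1,\dots$ the *levels*.

For every $j\ge j_0$ and every reduced word $v$ of length $N_j$, choose $\varphi_j(v)$ independently and uniformly from $\{2N_j+1,\dots,3N_j\}$. Define

$$C_j=\{g:|g|>N_j\text{ and }|g|=\varphi_j(g|_{N_j})\}.$$

Every infinite reduced word has exactly one prefix in $C_j$, so simple random walk hits $C_j$ almost surely. Let $\mu_j$ be the law of the first point hit. Let $\mu_0$ be uniform on the two generators and their inverses. Put

$$\mu=p_0\mu_0+\sum_{j\ge j_0}p_j\mu_j.$$

This measure is generating. If $3N_{j-1}\le R<3N_j$, then $\log R\asymp4^j$ and

$$\mu\{|g|>R\}\le\sum_{i\ge j}p_i=O(4^{-j}\log j)=O\!\left(\frac{\log\log\log R}{\log R}\right).$$

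Counting the elements of a ball gives

$$\mu\{I>R\}\le\mu\{|g|>R/2\}+2\cdot3^{R/2}e^{-R}.$$

So both tail bounds hold for every $\varphi$. We show that the assertion about the boundary holds for almost every $\varphi$.

Take a simple random walk $(z_m)$ with limit $\xi=\xi_1\xi_2\cdots$, and an i.i.d. sequence of levels $(a_i)$ with law $(p_j)$. Take $z$, $a$ and $\varphi$ independent. Define $w_i$ by continuing $z$ from $w_{i-1}$ for one step if $a_i=0$, and until it hits $w_{i-1}C_{a_i}$ otherwise. Given $\varphi$, this is the $\mu$-walk, and its limit is $\xi$.

### 4.2. Jumps visible from the boundary

For $x\in F_2$ and $j\ge j_0$, let $J_j(x)$ be the vertex of the ray $[x,\xi)$ at distance $\varphi_j((x^{-1}\xi)|_{N_j})$ from $x$. Put $J_0(x)=x$. These maps depend only on $\xi$ and $\varphi$. Let

$$r_i=d(w_i,J_{a_i}(w_{i-1})).$$

We claim that $\mathbb E(r_1\mid\varphi)\le3$. If $a_1=0$, then $r_1=1$. Suppose $a_1=j\ne0$. Write $\xi=g_1\xi'$, where $\xi'$ is a uniform infinite reduced word independent of $g_1$. Let $\kappa$ be the number of letters of $g_1$ cancelled in this product. Then $\mathbb P(\kappa\ge m)\le3^{-m}$, so $\mathbb E\kappa\le\frac12$.

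If $\kappa\le N_j$, then $\xi$ and $g_1$ have the same prefix of length $N_j$. Hence $J_j(1)=\xi|_{|g_1|}$ and $r_1=2\kappa$. Otherwise $r_1\le6N_j\le6\kappa$. This proves the claim.

Given $\varphi$, the sequence $(a_i+r_i)$ is stationary and ergodic, with mean less than $4$. So almost surely, for all large $j$,

$$\sum_{i\le n_j}(a_i+r_i)\le4n_j.\tag{6}$$

Let $S_j$ be the set of vertices reachable from $1$ at total cost at most $4n_j$ by the following moves:

- a step to a neighbour, at cost $1$;
- a jump $x\mapsto J_i(x)$ with $j_0\le i\le j$, at cost $i$.

The set $S_j$ depends only on $\xi$ and $\varphi$. Since $\frac46+\sum_{i\ge1}6^{-i}<1$, induction shows that there are at most $6^m$ sequences of moves of cost $m$. Thus there are at most $6^{4n_j+1}\le2^{15n_j}$ admissible sequences.

**Lemma 7.** *Almost surely, for all large $j$ and all distinct $x,x'\in S_j$,*

$$|J_j(x)|>2\Delta_j,\qquad d(J_j(x),J_j(x'))>2\Delta_j.$$

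*Proof.* Jumps do not increase the distance to $[1,\xi)$. So $S_j$ is contained in the set $\Omega_j$ of vertices of length at most $12n_jN_j$ lying within $4n_j$ of that ray. The set $\Omega_j$ depends only on $\xi$.

For $x\in\Omega_j$, write $x=(\xi|_p)v$, where $\xi|_p$ is the nearest vertex of the ray. Put $\beta(x)=p-|v|$, so that $-4n_j\le\beta(x)\le12n_jN_j$. For $m>4n_j$, the vertex of $[x,\xi)$ at distance $m$ from $x$ is $\xi|_{m+\beta(x)}$, and the $m$-th letter of $x^{-1}\xi$ is $\xi_{m+\beta(x)}$. The first inequality now follows from (5).

We next show that, almost surely for all large $j$, the map

$$x\longmapsto(x^{-1}\xi)|_{N_j}\tag{7}$$

is injective on $\Omega_j$. Suppose $x$ and $x'$ have the same image. If $\beta(x)=\beta(x')$, then $x^{-1}\xi=x'^{-1}\xi$. This forces $x=x'$, since $\xi$ almost surely has trivial stabilizer. Otherwise there are distinct integers $\beta,\beta'$ in the above range with

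$$\xi_{m+\beta}=\xi_{m+\beta'}\qquad(N_j/2<m\le N_j).$$

Given the preceding letters, a letter of $\xi$ takes any prescribed value with probability at most $\frac13$. So the probability that such a pair exists is at most $(17n_jN_j)^2\,3^{-N_j/2}$. This is summable, which proves the injectivity assertion.

Now condition on a point $\xi$ for which (7) is injective, and on all $\varphi_i$ with $i\ne j$. Examine the admissible sequences of moves in order of increasing length. Whenever an endpoint $x$ appears for the first time, reveal $\varphi_j((x^{-1}\xi)|_{N_j})$. Each endpoint is determined by values revealed earlier.

By injectivity, each newly revealed value is uniform, conditionally on the earlier ones. Thus $J_j(x)$ is uniform on $N_j$ vertices of a geodesic. At most $4\Delta_j+1$ of these lie within $2\Delta_j$ of any given earlier point $J_j(x')$. The second inequality therefore fails with conditional probability at most

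$$2^{30n_j}(4\Delta_j+1)/N_j\le5\cdot2^{-40n_j}.$$

Borel–Cantelli finishes the proof. ∎

### 4.3. An invariant that the limit point does not determine

Let $\tau_j=\min\{i:a_i\ge j\}$ and $R_j=w_{\tau_j-1}$. We have

$$\mathbb P(\tau_{j+1}>n_j)\le e^{-p_{j+1}n_j}=(j+1)^{-2}.$$

So almost surely, for all large $j$, we have $\tau_{j+1}\le n_j$, inequality (6) holds, and the conclusion of Lemma 7 holds. Call such $j$ *good*.

Define $\Pi_j:F_2\to F_2$ as follows. If there is exactly one $x\in S_j$ with $d(y,J_j(x))\le\Delta_j$, put $\Pi_j(y)=x$. Otherwise put $\Pi_j(y)=y$. Let $\Phi_j$ be the $n_j$-th iterate of $\Pi_j$. It depends only on $\xi$ and $\varphi$.

Let $j$ be good and $n<\tau_{j+1}$. By (6), all of $w_0,\dots,w_n$ lie in $S_j$. There are two cases.

- None of the first $n$ steps has level $j$. Then $|w_n|\le\Delta_j$ by (5), so Lemma 7 gives $\Pi_j(w_n)=w_n$.
- The last step of level $j$ among them has index $i$. Then $d(w_n,J_j(w_{i-1}))\le r_i+3n_jN_{j-1}\le\Delta_j$, so Lemma 7 gives $\Pi_j(w_n)=w_{i-1}$.

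Starting from $R_{j+1}$, the iterates of $\Pi_j$ therefore run backwards through the starting points of the level-$j$ steps, and stop at $R_j$. Hence, almost surely,

$$\Phi_j(R_{j+1})=R_j\qquad\text{for all large }j.\tag{8}$$

By Fubini's theorem, we may fix $\varphi$ so that (8) holds almost surely for the corresponding $\mu$-walk. Define

$$\widetilde R_j=\lim_{m\to\infty}\Phi_j\circ\dots\circ\Phi_{m-1}(R_m),$$

with value $1$ when the limit is undefined. By (8), $\mathbb P(\widetilde R_j=R_j)\to1$.

The point $R_m$ is the position from which the path takes its first step longer than $2N_m$. Deleting an initial segment of the path changes neither $\xi$ nor $R_m$ for large $m$. So $\widetilde R_j$ is a shift-invariant function of the path, and hence a function on the Poisson boundary.

Suppose the Poisson boundary were generated by $\xi$. Then $\widetilde R_j=\psi_j(\xi)$ for measurable functions $\psi_j$, and

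$$\mathbb P(R_j=\psi_j(\xi))\longrightarrow1.\tag{9}$$

The string $\mathbf a=(a_1,\dots,a_{\tau_j-1})$ is independent of $z$, and $R_j$ is a function $R(z,\mathbf a)$. For a finite string $v$ of levels less than $j$, let $v0$ be $v$ followed by $0$. Then

$$\mathbb P(\mathbf a=v0)=p_0\,\mathbb P(\mathbf a=v),\qquad d\big(R(z,v0),R(z,v)\big)=1.$$

Condition on $z$, which determines $\xi$, and sum over the strings $v$ with $R(z,v)=\psi_j(\xi)$. This gives

$$\mathbb P(R_j\ne\psi_j(\xi))\ge p_0\,\mathbb P(R_j=\psi_j(\xi)),$$

contradicting (9). Theorem B follows. ∎

## 5. Hyperbolic spaces: proof of Theorem C

By [MT, Theorem 1.1], $w_no$ converges almost surely to a point of $\partial Y$, and the hitting measure $\lambda$ has no atoms. By Proposition 2, it suffices to construct short lists.

Extend the Gromov product to $Y\cup\partial Y$ by lower limits. Choose $\delta$ so that, for every base point,

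$$(x|z)\ge\min\{(x|y),(y|z)\}-\delta,$$

and so that $(y|\eta)_x+(x|\eta)_y\ge d(x,y)-\delta$ for $x,y\in Y$ and $\eta\in\partial Y$.

**Step 1: boundedly many elements at each distance.** Let $u$ be a loxodromic WPD element, with attracting point $u^+$. The WPD property says that for each $r$ there is $m$ such that only finitely many elements move both $o$ and $u^mo$ by at most $r$.

Choose $s_1\in\Gamma$ with $s_1u^+\ne u^+$, and put $S=\{1,s_1\}$. There is a constant $K$ with the following two properties.

- For each $g$, some $\hat g\in gS$ satisfies $(\hat g^{-1}o|u^+)_o\le K$. This holds because no point has large Gromov product with both $u^+$ and $s_1u^+$.
- For every $l\ge0$, $(u^lo|u^+)_o\ge|u^l|-K$. This holds because $(u^lo)$ is a quasigeodesic.

Put $K'=4K+2\delta+|s_1|$. Take $m$ from the WPD property for $r=1+4K'+4\delta$, and let

$$V=\{\eta\in\partial Y:(\eta|u^+)_o>|u^m|+K+\delta\}.$$

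The translates of $V$ by powers of $u$ cover $\partial Y$, except possibly for one point. Hence $c_0=\min_{s\in S}\lambda(sV)>0$, and $g\lambda(\hat gV)\ge c_0$ for every $g$.

Let $x=\hat g^{-1}o$, $\eta\in V$ and $l\in\{0,m\}$. Hyperbolicity gives

$$(x|\eta)_o\le K+\delta,\qquad(x|u^lo)_o\le2K+\delta,\qquad(u^lo|\eta)_o\ge|u^l|-K-\delta.$$

Use the inequality $(x|\eta)_y\le(x|\eta)_o+d(o,y)-(y|\eta)_o$ and translate by $\hat g$. For $\xi\in\hat gV$, we obtain

$$(o|\xi)_{\hat gu^lo}\le K',\qquad\big|d(o,\hat gu^lo)-|g|-|u^l|\big|\le K'.$$

Any two points $y,y'$ with $(o|\xi)_y,(o|\xi)_{y'}\le K'$ satisfy

$$d(y,y')\le|d(o,y)-d(o,y')|+2K'+4\delta.$$

So if $\xi\in\hat fV\cap\hat gV$ and $\big||f|-|g|\big|\le1$, then $\hat f^{-1}\hat g$ moves both $o$ and $u^mo$ by at most $r$. Therefore

$$\sup_{\xi,t}\#\{g:\xi\in\hat gV,\ t\le|g|\le t+1\}<\infty.\tag{10}$$

When $\|F\|=\sup_{g\in F}|g|$, the sets $E_g=\hat gV$ already have the required properties. It remains to treat finite $F$.

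**Step 2: logarithmically many distances.** For every $y\in Y$,

$$\lambda\{\eta:(y|\eta)_o\ge L\}^2\le(\lambda\otimes\lambda)\{(\eta,\eta'):(\eta|\eta')_o\ge L-\delta\}.$$

The right side tends to $0$ as $L\to\infty$, because $\lambda$ has no atoms. Put $\varepsilon=c_0/6$. We can thus fix $L>0$ such that

$$g\lambda\{\xi:(y|\xi)_{go}\ge L\}\le\varepsilon\qquad\text{for all }g\in\Gamma,\ y\in Y.\tag{11}$$

Put $L'=L+3\delta$ and $N(\xi,t)=\#\{f\in F:(fo|\xi)_o\ge t\}$. Call $t$ a *halving distance* for $\xi$ if

$$N(\xi,t-L')\ge1\quad\text{and}\quad N(\xi,t+L')\le\tfrac12N(\xi,t-L').$$

The function $N(\xi,\cdot)$ is nonincreasing. So a $2L'$-separated set of halving distances has at most $1+\log_2\#F$ members. All halving distances for $\xi$ are therefore covered by that many intervals of length $4L'$.

Fix $g\in F$, put $t=|g|$, and let $\xi$ have law $g\lambda$. The set

$$M=\{f\in F:(fo|go)_o\ge t-L-2\delta\}$$

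contains $g$. By (11), the event $G=\{(o|\xi)_{go}<L\}$ has probability at least $1-\varepsilon$. On $G$ we have $(go|\xi)_o\ge t-L-\delta$, and hence $N(\xi,t-L')\ge\#M$.

Also on $G$, every $f$ counted by $N(\xi,t+L')$ belongs to $M$ and satisfies $(fo|\xi)_{go}\ge L$. By (11),

$$\mathbb E\big[1_G\,N(\xi,t+L')\big]\le\varepsilon\,\#M.$$

Markov's inequality shows that $|g|$ is a halving distance for $\xi$ with probability at least $1-3\varepsilon$.

Finally, set

$$E_g=\{\xi\in\hat gV:|g|\text{ is a halving distance for }\xi\}.$$

Then $g\lambda(E_g)\ge c_0/2$. By (10), each point lies in $O(1+\log\#F)$ of these sets. Thus $(\partial Y,\lambda)$ has short lists, and Theorem C follows. ∎
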